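\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bd}{\partial}

\title{Conjugacy in Two-Dimensional Automatic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjugacy problem is solved for automatic groups of cohomological
dimension two, and more generally for finitely presented subgroups of
two-dimensional groups with quadratic Dehn function.
\end{abstract}

\maketitle

\section{Introduction}

Does every automatic group have solvable conjugacy problem? The
question was raised in~\cite[Question~2.5.8]{E+}, and the recent
survey~\cite{BRS} reports that it is still unanswered. We answer it
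for groups of cohomological dimension two. We do not settle it in
higher dimensions.

The conjugacy problem is solvable in biautomatic groups~\cite{GS}. It
can be unsolvable in combable groups~\cite{B}, in finitely presented
subgroups of biautomatic groups~\cite{BBMS}, and in asynchronously
automatic groups of dimension two. See~\cite{BRS} for these examples
and~\cite{E+} for the general theory.

\begin{theorem}\label{automatic} An automatic group of dimension at
most two has solvable conjugacy problem, and so does each of its
finitely presented subgroups.
\end{theorem}

Throughout, dimension means cohomological dimension over $\Z$, and
automatic means synchronously automatic. Every group with a finite
aspherical presentation has dimension at most two. The Dehn function of
an automatic group is at most quadratic~\cite[Theorem~2.3.12]{E+}, so
Theorem~\ref{automatic} is a special case of the next result.

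\begin{theorem}\label{quadratic} Let $G$ be a finitely presented
subgroup of a finitely presented group which has dimension at most two
and at most quadratic Dehn function. Fix a word length on $G$. There is
a constant $C$ such that the following hold for all $n\ge 1$ and all
$u,v\in G$ with $\abs u+\abs v\le n$.
\begin{enumerate}
\item\label{conjugator} If $u$ and $v$ are conjugate in $G$, they are
conjugate by an element of length at most $2^{Cn^4}$.
\item\label{centralizer} The centralizer of $u$ in $G$ is generated by
elements of length at most $2^{Cn^4}$.
\end{enumerate}
In particular $G$ has solvable conjugacy problem and finitely generated
centralizers of elements.
\end{theorem}

Rips conjectured that a quadratic Dehn function by itself makes the
conjugacy problem solvable. The closest earlier result we know of is
due to Olshanskii and Sapir~\cite{OS1}, who proved the conjecture for
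multiple HNN extensions of free groups. These groups have dimension at
most two. Two examples of the same authors show that neither hypothesis
of Theorem~\ref{quadratic} can be dropped. One is a multiple HNN
extension of a free group with Dehn function $n^2\log n$~\cite{OS1},
the other has quadratic Dehn function~\cite{OS2}, and in both the
conjugacy problem is unsolvable.

Our approach has a parallel in work of Gilman~\cite{Gi}. He studies an automatic
group $F/N$ through free generators of $N$, each carrying a significant
letter which cancellation cannot reach. By repeating a cycle of an
automaton many times he turns an asymptotic condition on these letters
into a condition on the cycle itself~\cite[Lemma~4.2]{Gi}. We use
significant cells, which exist in dimension two
and are compatible with translation, and we repeat the relation $ug=gv$.
The idea of repeating that relation goes back to Rips, whose heuristic
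argument is explained in~\cite{OS1}.

Repetition yields a thin homology between two loops. The main difficulty
is that a cross section of a homology may be disconnected, with
components representing various powers of $u$ rather than $u$ itself.
Lemmas~\ref{proportional} and~\ref{narrow} overcome it.

\section{Preliminary Definitions and Lemmas}

\subsection{Chains}

Let $G$ be finitely presented. By adding generators we may choose a
finite presentation whose relators have length at most $3$. This
changes only the constant in Theorem~\ref{quadratic}. Let $X$ be the
Cayley complex, on which $G$ acts freely from the left. The word cell
will mean $2$-cell. A cell has at most three edges, and its vertices
are within distance $1$ of each other. Its base vertex is the vertex at
which its relator begins. Paths are edge paths, distances are measured
in the $1$-skeleton, and $B(x,\rho)$ is the set of vertices within
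distance $\rho$ of $x$.

Write $C_i$ for the $\Z G$-module of integral cellular $i$-chains of
$X$, and $Z\subset C_1$ for the module of cycles. As $X$ is simply
connected, $Z=\bd C_2$. A filling of $z\in Z$ is a chain $b$ with $\bd
b=z$. The norm $\norm b$ of a chain is the sum of the absolute values
of its coefficients. We use the same symbol for a path and its chain.
In any graph a cycle $z$ is a sum of simple closed paths which lie in
its support and have total length $\norm z$.

\subsection{Significant cells}

A prefix closed combing with uniqueness is a spanning tree of the
Cayley graph, and the significant letters of~\cite{Gi} mark the edges
outside that tree. The coefficients of a cycle on those edges are its
coordinates in the Schreier basis of $Z$. These coordinates depend on
the tree, and we need coordinates which $G$ permutes.

\begin{definition}\label{significant} $G$ has significant cells if
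there are a homomorphism of $\Z G$-modules $s:Z\to C_2$ and a constant
$K$ such that $\bd sz=z$ and $\norm{sz}\le K\norm z^2$ for all $z\in
Z$. The cells occurring in $sz$ are the significant cells of $z$.
\end{definition}

For any homomorphism $s:Z\to C_2$ the map $s\bd:C_2\to C_2$ commutes
with $G$. Since there are finitely many orbits of cells, it multiplies
norms by a bounded factor and moves cells a bounded distance. Thus the
significant cells of $z$ cannot be avoided: every filling of $z$ passes
near each of them.

The next two lemmas use arguments of Gersten~\cite{Ge}; see
also~\cite{HM}.

\begin{lemma}\label{existence} If $G$ has dimension at most two and at
most quadratic Dehn function, then $G$ has significant cells.
\end{lemma}

\begin{proof} The sequence $0\to Z\to C_1\to C_0\to\Z\to 0$ is exact,
and $C_0$ and $C_1$ are free. Hence $Z$ is
projective~\cite[Lemma~VIII.2.1]{Br}, and $\bd:C_2\to Z$ has a section
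$s$. Write $z\in Z$ as a sum of closed paths of total length $\norm z$
and fill each by a van Kampen diagram of least area. We obtain a
filling $b$ whose norm is at most a constant times $\norm z^2$, and
$sz=s\bd b$.
\end{proof}

\begin{lemma}\label{subgroup} A group $G$ as in
Theorem~\ref{quadratic} has significant cells.
\end{lemma}

\begin{proof} Let $G'$ be the ambient group. Choose a presentation for
it whose generators include those of $G$, so that the Cayley graph of
$G$ is a subgraph of that of $G'$. Use primes for the objects attached
to $G'$, with $s'$ given by Lemma~\ref{existence}. As $G$ has dimension
at most two, there is a section $s:Z\to C_2$ as before. We must bound
it.

The quotients $D_i=C_i'/C_i$, $i=0,1$, are free $\Z G$-modules. Both
graphs are connected, so the homology sequence of the pair gives an
exact sequence
\[
0\to Z'/Z\to D_1\to D_0\to 0.
\]
Thus $Z'/Z$ is projective over $\Z G$, and there is a $\Z G$-linear
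retraction $\pi:Z'\to Z$. Because $Z$ is finitely generated, $s'Z$ lies
in the span of finitely many $G$-orbits of cells. On this span
$s\pi\bd$ multiplies norms by a bounded factor. For $z\in Z$ we have
$sz=s\pi\bd s'z$, and the bound for $s'$ yields one for $s$.
\end{proof}

From now on $G$ is as in Theorem~\ref{quadratic}, and $s$ and $K$ are
as in Definition~\ref{significant}. We take $K$ to be a positive
integer. The following lemma is a homological version of a result of
Papasoglu~\cite{P}.

\begin{lemma}\label{radius} After $K$ is increased, the significant
cells of each closed path of length $\ell$ lie within distance $K\ell$
of its initial vertex.
\end{lemma}

\begin{proof} Let $b$ be a filling of the path of least norm, so that
$\norm b\le K\ell^2$. Let $b_t$ be the part of $b$ on those cells all
of whose vertices are farther than $t$ from the initial vertex, and put
$m(t)=\norm{b_t}$. Suppose $t>\ell$. Then $\bd b$ vanishes on the edges
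of $b_t$, and any other cell of $b$ containing one of these edges
belongs to $b_{t-1}$. Therefore $\norm{\bd b_t}\le 3(m(t-1)-m(t))$. As
$b-b_t+s\bd b_t$ is also a filling, minimality gives
\[
m(t)\le 9K\,(m(t-1)-m(t))^2 .
\]
If $m(t)\ge 1$, it follows that $\sqrt{m(t-1)}\ge\sqrt{m(t)}+1/(9\sqrt
K)$. Hence $m(t)=0$ once $t>(9K+1)\ell$. The significant cells are
those of $s\bd b$, and they lie a bounded distance from cells of $b$.
\end{proof}

\subsection{Cyclic quotients}

Fix $u\ne 1$ in $G$. A group of finite dimension is torsion free, so
$U=\langle u\rangle$ is infinite cyclic and $\Z U=\Z[u,u\inv]$. Let
$Y=U\backslash X$. Then $H_1(Y)=\pi_1(Y)=U$.

\begin{definition}\label{degree} A cycle $z$ in $Y$ has degree
$\theta(z)=a$ if its homology class is $u^a$.
\end{definition}

A closed path of degree $a$ at the vertex $Uy$ lifts to a path from $y$
to $u^ay$. In particular $\abs{y\inv uy}$ is the least length of a
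closed path of degree $1$ at $Uy$.

\begin{lemma}\label{descent} Every cycle $z$ of degree $0$ in $Y$ is
the projection of some $\tilde z\in Z$. The projection $Sz$ of $s\tilde
z$ depends only on $z$. The map $S$ is additive, and $\bd Sz=z$.
\end{lemma}

\begin{proof} As $z$ is a boundary, we may take $\tilde z$ to be the
boundary of a lift of a filling. Two choices of $\tilde z$ differ by a
cycle $(u-1)f$ with $f\in C_1$. Since $C_0$ is free over the integral
domain $\Z U$, the equation $(u-1)\bd f=0$ implies $f\in Z$. Then
$s(u-1)f=(u-1)sf$ projects to $0$. The remaining assertions are clear.
\end{proof}

\section{Finding Short Conjugates}

Suppose that $g\inv ug=v$, that $u\ne 1$, and that $\abs u+\abs v\le
n\le\abs g$. Shortest words for $u$ and $v$ label closed paths $p$ and
$q$ in $Y$ at the vertices $U$ and $Ug$ respectively. Both have degree
$1$. Put
\[
c=S(q-p).
\]
In this section we show that $c$ is thin on average, and that $u$ has a
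short conjugate wherever $c$ is thin.

\begin{lemma}\label{pumping} $\norm c\le 16Kn\abs g$.
\end{lemma}

\begin{proof} For $m\ge 1$ the closed path in $X$ with label
$gv^mg\inv u^{-m}$ has length at most $mn+2\abs g$ and projects to the
cycle $m(q-p)$. Projection does not increase norms, so
\[
m\norm c\le K(mn+2\abs g)^2.
\]
Take $m$ to be the least integer with $mn\ge\abs g$. Then $mn\le 2\abs
g$, and the lemma follows.
\end{proof}

For a cell $\sigma$ of $Y$ and a cycle $z$ in $Y$ let $L_\sigma(z)$ be
the coefficient of $\sigma$ in $S(z-\theta(z)p)$. Then $L_\sigma$ is
additive, $L_\sigma(p)=0$, and $L_\sigma(q)$ is the coefficient of
$\sigma$ in $c$. Far from $\sigma$ the functions $L_\sigma$ and
$\theta$ are locally proportional.

\begin{lemma}\label{proportional} Let $x$ be a vertex of $\sigma$. Let
$z$ and $z'$ be closed paths in $Y$ of length at most $m$ whose initial
vertices are within distance $m$ of each other. If the initial vertex
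of $z$ is farther than $8Km$ from $x$, then
\[
\theta(z)L_\sigma(z')=\theta(z')L_\sigma(z).
\]
\end{lemma}

\begin{proof} Put $a=\theta(z)$ and $b=\theta(z')$. By going out and
back along a connecting path we may assume that $z'$ begins where $z$
does and has length at most $3m$. Its chain is unchanged. Lift $z$ and
$z'$ to paths $\alpha$ and $\beta$ from a vertex $y$ of $X$ to $u^ay$
and $u^by$. Then
\[
\kappa=\alpha+u^a\beta-u^b\alpha-\beta
\]
is a closed path at $y$ of length at most $8m$. By Lemma~\ref{radius}
no lift of $\sigma$ occurs in $s\kappa$.

Let $\tilde p$ be the lift of $p$ from $1$ to $u$, and let $\gamma$ be
any path from $1$ to $y$. The chain $\omega=\tilde p+(u-1)\gamma$
projects to $p$ and has boundary $(u-1)y$. Write $[i]$ for the element
$(u^i-1)/(u-1)$ of $\Z U$. The chains
\[
A=\alpha-[a]\omega,\qquad A'=\beta-[b]\omega
\]
are cycles which project to $z-ap$ and $z'-bp$, and
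\[
\kappa=(1-u^b)A-(1-u^a)A'.
\]
Fix a lift $\tilde\sigma$ of $\sigma$. The parts of $sA$ and $sA'$ on
its $U$-orbit are $f\tilde\sigma$ and $f'\tilde\sigma$ for some
$f,f'\in\Z U$. Applying $s$ to the last equation gives
$(1-u^b)f=(1-u^a)f'$, whence $[b]f=[a]f'$. Now set $u=1$. Then $[a]$,
$[b]$, $f$ and $f'$ become $a$, $b$, $L_\sigma(z)$ and $L_\sigma(z')$.
\end{proof}

Consider the subcomplex of $Y$ consisting of $p$, $q$ and the closed
cells of $c$. Let $Y_0$ be its component containing $p$, and let $c'$
be the part of $c$ in $Y_0$. If $q$ were not in $Y_0$, the boundary
$\bd c'=-p$ would have nonzero degree. Thus $Y_0$ contains $q$, and
$\bd c'=q-p$.

The mass of a set of cells is the norm of the part of $c'$ on them. For
a set $V$ of vertices let $\mu(V)$ be the mass of the cells with base
vertex in $V$.

\begin{definition}\label{thin} Put $\lambda=320Kn$. A vertex $x$ of
$Y_0$ is thin if $\mu(B(x,\rho))\le\lambda\rho$ for every integer
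$\rho\ge 1$.
\end{definition}

\begin{lemma}\label{narrow} At each thin vertex there is a closed path
of degree $1$ and length at most $W=C_0n^4$, where $C_0\ge 1$ is an
integer depending only on $K$.
\end{lemma}

The proof cuts $c'$ into pieces along spheres, a device familiar from
isoperimetric inequalities~\cite{W}. We then follow the degree from $p$
across the pieces to a neighborhood of the thin vertex.

\begin{proof} Let $x$ be thin. Put
\[
E=70K,\qquad \Lambda=540E^2\lambda^2,\qquad \delta=16\Lambda,\qquad
r=E\delta,
\]
and for $j\ge 0$ put $\delta_j=2^j\delta$ and $\rho_j=E\delta_j$. If
$x$ is within distance $2r$ of $p$ or $q$, the required path exists
with length at most $4r+n$. So assume otherwise. Then $x$ is a vertex
of a cell $\sigma$ of $c'$. Write $L=L_\sigma$, and note that $L(p)=0$
and $L(q)\ne 0$.

We first choose the spheres. Among the vertices $y$ of $Y_0$ with
$\rho_j\le d(x,y)<2\rho_j$ take a maximal set $N_j$ whose members are
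more than $\delta_j$ apart. For $y\in N_j$ a path in $Y_0$ from $y$ to
$x$ contains, for each $i$ with $1\le i\le\delta_j/2$, an edge whose
ends are at distances $i-1$ and $i$ from $y$. At most $n$ of these
edges lie on $p$ or $q$, and the rest lie on cells of $c'$. Hence
\[
\mu(B(y,\delta_j/2))\ge(\delta_j/2-n)/3\ge\delta_j/12.
\]
These balls are disjoint and lie in $B(x,3\rho_j)$, where $\mu$ is at
most $3E\lambda\delta_j$. Consequently $N_j$ has at most $36E\lambda$
members.

For $y\in N_j$ and an integer $t$ between $\delta_j$ and $2\delta_j$,
consider the cells of $c'$ whose base vertex $w$ satisfies
$\abs{d(y,w)-t}\le 2$. All these base vertices lie in $B(x,3\rho_j)$,
and each cell is counted for at most five values of $t$. So for some
$t=t_y$ these cells have mass at most $15E\lambda$. We say that they
are marked at stage $j$. The cells marked at stage $j$, over all $y\in
N_j$, have total mass at most $\Lambda$. Their vertices are at
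distances between $3\rho_j/4$ and $3\rho_j$ from $x$.

Let $T$ be the graph formed by the edges of $p$, $q$ and the marked
cells. We claim that each component of $T$ has at most $\delta$ edges.
Take a vertex of $T$ at distance $\rho$ from $x$, so that $\rho\ge
3r/4$. At most five stages contribute edges whose ends are at distances
between $\rho/2$ and $2\rho$ from $x$. Hence $T$ has at most
$15\Lambda+n\le\delta$ such edges. A path from our vertex which left
this range would use at least $\rho/2-1>\delta$ of them. The claim
follows.

Next we cut. List the finitely many balls $B(y,t_y)$ in some order, and
assign each cell of $c'$ to the first ball containing its base vertex.
This gives
\[
c'=c_0+\sum_y c_y,
\]
where $c_0$ is the part on the unassigned cells. By maximality of the
sets $N_j$, the base vertices of the cells of $c_0$ are at distance
less than $r$ from $x$.

Suppose that an edge lies on cells from two different summands. Some
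ball $B(y,t_y)$ contains the base vertex of just one of these two
cells. The base vertices of all cells on the edge are within distance
$2$ of each other, so every cell of $c'$ on the edge is marked. On any
other edge the boundary of a summand agrees with $q-p$ or with $0$.
Therefore the boundary of each summand is supported in $T$. Moreover
the edges of $c_0$ are within distance $r$ of $x$, so they miss $p$,
$q$ and the cells marked at stages $j\ge 1$. It follows that
\begin{equation}\label{central}
\norm{\bd c_0}\le 3\Lambda.
\end{equation}

Call a closed path short if its length is at most $\delta$. The cycles
in a component of $T$ are generated by the short closed paths in it.
Call the component initial if it contains a short closed path $z$ with
$\theta(z)\ne 0$ and $L(z)=0$. For a cycle supported in $T$ let
$\theta_0$ be the degree of its part in the initial components. Clearly
$\theta_0$ is additive.

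The component containing $p$ is initial. The component containing $q$
is not, for otherwise Lemma~\ref{proportional} with $m=\delta$ would
give $L(q)=0$. Thus
\begin{equation}\label{ends}
\theta_0(\bd c')=\theta_0(q-p)=-1.
\end{equation}

On the other hand $\theta_0(\bd c_y)=0$ for every $y\in N_j$. To see
this consider the components of $T$ which meet the support of $\bd
c_y$. If none is initial, there is nothing to prove. Suppose that one
is, and let $z$ be a short closed path in it with $\theta(z)\ne 0$ and
$L(z)=0$. All the components under consideration lie in
$B(y,4\delta_j)$, and so at distance at least
$(E-4)\delta_j>64K\delta_j$ from $x$. By Lemma~\ref{proportional} with
$m=8\delta_j$, we have $L(z')=0$ for every short closed path $z'$ in
any of them. Hence each of these components either is initial or
carries only cycles of degree $0$. It follows that $\theta_0(\bd
c_y)=\theta(\bd c_y)=0$.

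Together with~(\ref{ends}) this gives $\theta_0(\bd c_0)=-1$. So the
part of $-\bd c_0$ in the initial components is a cycle of degree $1$.
It lies within distance $r$ of $x$, and by~(\ref{central}) it is a sum
of at most $3\Lambda$ closed paths of total length at most $3\Lambda$.
Join each of them to $x$ and traverse them in turn. The result is a
closed path at $x$ of degree $1$ and length at most $3\Lambda(2r+1)$.
As $\Lambda$ and $r$ are constant multiples of $n^2$, the lemma is
proved.
\end{proof}

\section{Finding Short Conjugators}

We keep the assumptions and notation of the previous section. The
vertices which are not thin can be covered by balls of small total
size, and jumping over these balls breaks $g$ into steps between short
conjugates of $u$.

\begin{lemma}\label{factorization} There is a factorization
$g=u^ag_1\cdots g_k$ with the following properties.
\begin{enumerate}
\item The elements $w_0=u$ and $w_i=g_i\inv w_{i-1}g_i$ have length at
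most $W$, and $w_k=v$.
\item $\abs{g_i}\le 1+e_i$ for numbers $e_i\ge 0$ with
$e_1+\cdots+e_k\le\abs g/4$.
\end{enumerate}
\end{lemma}

\begin{proof} For each vertex of $Y_0$ which is not thin choose a ball
about it, of integer radius $\rho\ge 1$, on which $\mu$ exceeds
$\lambda\rho$. Go through these finitely many balls in order of
decreasing radius, keeping each one which is disjoint from those
already kept. Let the balls kept have radii $r_1,\ldots,r_l$, and let
$B_1,\ldots,B_l$ be the concentric balls of twice these radii. The
$B_h$ cover the vertices which are not thin, and by Lemma~\ref{pumping}
\[
r_1+\cdots+r_l\le\norm c/\lambda\le\abs g/20.
\]

Call a vertex narrow if there is a closed path at it of degree $1$ and
length at most $W$. The vertices $U$ and $Ug$ are narrow. By
Lemma~\ref{narrow} every vertex of $Y_0$ which is not narrow lies in
some $B_h$.

Choose a simple path in $Y_0$ from $U$ to $Ug$, and travel along it as
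follows until $Ug$ is reached. From a narrow vertex move to the next
vertex. From any other vertex choose a ball $B_h$ containing it, and
jump to the vertex following the last vertex of the path in $B_h$, or
to $Ug$ if $Ug\in B_h$. This jump covers a distance of at most
$4r_h+1\le 5r_h$, and no ball is used twice.

Let $x_0=U,x_1,\ldots,x_k=Ug$ be the narrow vertices visited. Then
$d(x_{i-1},x_i)\le 1+e_i$, where $e_i$ is the sum of $5r_h$ over the
balls used between these two visits. Thus $\sum e_i\le\abs g/4$. Lift
shortest paths between consecutive $x_i$ to a path in $X$ starting at
$1$. We obtain elements $y_0=1,y_1,\ldots,y_k$ with $x_i=Uy_i$, and we
put $g_i=y_{i-1}\inv y_i$. Then $w_i=y_i\inv uy_i$ has length at most
$W$ because $x_i$ is narrow. Finally $y_k\in Ug$, so $g=u^ay_k$ for
some $a$, and $w_k=v$.
\end{proof}

We can now prove Theorem~\ref{quadratic}. The case $u=1$ is trivial, so
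assume $u\ne 1$. Let $M$ be the number of elements of $G$ of length at
most $W$. As $W=C_0n^4$, there is a constant $C$, independent of $n$,
with $\max(n,4M+2)\le 2^{Cn^4}$.

Consider a factorization as in Lemma~\ref{factorization}. If $w_h=w_j$
with $h<j\le i$, we may delete $g_{h+1}\cdots g_j$ from $g_1\cdots
g_i$, and the remaining product still conjugates $u$ to $w_i$.
Continuing until no conjugate is repeated leaves fewer than $M$
factors. Hence for each $i$ there is $a_i\in G$ with
\begin{equation}\label{erased}
a_i\inv ua_i=w_i,\qquad \abs{a_i}\le M+e_1+\cdots+e_i.
\end{equation}

For assertion~(\ref{conjugator}) let $g$ be a shortest element
conjugating $u$ to $v$. If $\abs g<n$, we are done. Otherwise
Lemma~\ref{factorization} applies, and~(\ref{erased}) with $i=k$ gives
$\abs g\le M+\abs g/4$. Thus $\abs g\le 2M$.

For assertion~(\ref{centralizer}) it is enough to treat the case $v=u$,
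at the cost of doubling $n$ and increasing $C$. Let $g$ centralize $u$,
with $\abs g>\max(n,4M+2)$. Since $w_0=w_k=u$, we may take $a_0=a_k=1$
in~(\ref{erased}). The elements $h_i=a_{i-1}g_ia_i\inv$ centralize $u$,
and $g=u^ah_1\cdots h_k$. Further
\[
\abs{h_i}\le 2M+1+2(e_1+\cdots+e_i)\le 2M+1+\abs g/2<\abs g.
\]
By induction on length the centralizer is generated by its elements of
length at most $\max(n,4M+2)$.

The ambient group has a recursive bound on its Dehn function, so its
word problem is solvable, and hence so is that of $G$. To decide whether
$u$ and $v$ are conjugate in $G$, test the equation $g\inv ug=v$ for
all words $g$ of length at most $2^{Cn^4}$. This completes the proofs
of Theorems~\ref{automatic} and~\ref{quadratic}.

\end{document}
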